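# Universality and exact asymptotics of persistence for iterated sums and critical autoregressive processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $m$-fold iterated sums of any centred i.i.d. sequence with finite positive variance stay nonnegative for $n$ steps with probability $\sim Cn^{-\theta_m}$, where $\theta_m$ is the Brownian exponent. For increments attracted to a stable law, the probability is regularly varying with the exponent of the limit process. More generally, we treat the whole critical regime of autoregressive processes, where Dembo, Ding and Yan left the existence of the exponent open even for Gaussian noise. We show that the exponent exists and is universal under a moment condition whose threshold is sharp. A pure power law holds if and only if the roots on the unit circle satisfy an arithmetic condition of Brjuno type.

## 1. Introduction

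Let $\xi,\xi_1,\xi_2,\dots$ be i.i.d. and let
$$X_n=a_1X_{n-1}+\dots+a_LX_{n-L}+\xi_n\qquad(n\ge1),$$
with deterministic initial values. Put
$$Q(z)=z^L-\sum_i a_iz^{L-i},\qquad \tau=\min\{n\ge1:X_n<0\},\qquad p_n=\mathbb P(\tau>n).$$
We call $Q$ *critical of order $m\ge1$* if its roots lie in the closed unit disc, $1$ is a root of multiplicity $m$, and no root on the unit circle has larger multiplicity. The basic example is $Q=(z-1)^m$, which gives the $m$-fold iterated partial sums. The case $m=2$ is the integrated random walk.

### 1.1 Previous results

**Integrated random walks.** Sinai [Si] proved $p_n\asymp n^{-1/4}$ for the simple walk. Dembo, Ding and Gao [DDG] extended this to every centred law of finite variance. The asymptotics $p_n\sim Cn^{-1/4}$ were proved by Vysotsky [V] for special laws, and by Denisov and Wachtel [DW1] under a moment of order $2+\delta$. The latter authors note that finite variance is expected to suffice.

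**Higher iterated sums.** For $m\ge3$, Aurzada and Dereich [AD] proved $p_n=n^{-\theta_m+o(1)}$ under exponential moments.

**Heavy tails.** Profeta and Simon [PS] computed the exponent of integrated stable processes. For integrated walks, the exponent was known for a spectrally one-sided limit [DDG, V].

**General critical $Q$.** For Gaussian noise, Dembo, Ding and Yan [DDY] proved $C^{-1}n^{-C}\le p_n\le Cn^{-1/C}$. They showed that the exponent exists when the roots are $1,e^{\pm i\theta}$, and posed its existence in general as an open problem.

### 1.2 New results

**Theorem 1.** *Let $Q=(z-1)^m$ with $m\ge2$, and take zero initial values.*

(a) *If $\mathbb E\xi=0$ and $0<\mathbb E\xi^2<\infty$, then $p_n\sim Cn^{-\theta_m}$ for some $C\in(0,\infty)$. Here $\theta_m$ is the persistence exponent of $(m-1)$ times integrated Brownian motion.*

(b) *Suppose $(\xi_1+\dots+\xi_n)/b_n$ converges to a nondegenerate strictly $\alpha$-stable law giving mass $\rho\in(0,1)$ to $(0,\infty)$. Then $p_n$ is regularly varying with index $-\theta_m(\alpha,\rho)$, where $\theta_m(\alpha,\rho)$ is the persistence exponent of the $(m-1)$ times integrated stable process. In particular, $\theta_2(\alpha,\rho)=(1-\rho)/(1+\alpha\rho)$.*

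Theorem 1 is a special case of two general theorems. Let $Q$ be critical of order $m$, and let $\Lambda$ be its set of unimodular roots of multiplicity exactly $m$. Put $\gamma=(\lambda)_{\lambda\in\Lambda}\in\mathbb C^\Lambda$. Let $G$ be the compact group generated by $\gamma$ under coordinatewise multiplication. Let $\mathcal E$ be the space of real functions on $G$ that are complex linear combinations of the characters $g\mapsto g_\lambda$.

Let $h_j$ be the coefficient of $\xi_1$ in $X_{j+1}$. By partial fractions,
$$h_j=j^{m-1}H(\gamma^j)+\tilde h_j,\qquad H(g)=\sum_{\lambda\in\Lambda}c_\lambda g_\lambda, \tag{1.1}$$
where all $c_\lambda\ne0$ and $c_1>0$. The remainder $\tilde h_j$ is a linear combination of terms $j^l\lambda^j$, with $\lambda$ a unimodular root and $l\le m-2$, plus an exponentially small term.

We work in two settings. Each comes with an $\mathcal E$-valued Lévy process $(B_u)_{u\ge1}$ with $B_1=0$, and with the exponent
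$$\beta=-\lim_{s\to\infty}\frac{1}{\log s}\log\mathbb P\Big(t^{m-1}+\int_1^t(t-u)^{m-1}dB_u(g)>0\ \text{ on }[1,s]\times G\Big). \tag{1.2}$$
Proposition 5 shows that this limit exists in $(0,\infty)$.

**(F)** $Q$ is critical, and $B$ is the Brownian motion with covariance $\sum_\lambda|c_\lambda|^2g_\lambda\overline{g'_\lambda}$ per unit time. It is nondegenerate on $\mathcal E$, and $\beta$ depends only on $Q$. We assume $\mathbb E\xi=0$, $\mathbb E\xi^2=1$, and $\mathbb E|\xi|^p<\infty$ for some $p\ge2$ with $p>2\beta$. We set $\alpha=2$ and $b_n=\sqrt n$.

**(S)** $Q$ and $\xi$ are as in Theorem 1(b), and $B$ is $c_1$ times the limiting stable process. Here $\beta<1$, and we fix $p\in(\alpha\beta,\alpha)$.

For bounded noise $p_n$ can vanish, so an accessibility condition is needed. Let $\hat X_{n,j}$ be the value of $X_j$ when $\xi_i$ is replaced by $0$ for all $i>n$.

**(A)** For infinitely many $n$, $\ \mathbb P(\tau>n,\ \hat X_{n,j}\ge b_nj^{m-1}\text{ for all }j>n)>0$.

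Condition (A) holds if $\xi$ has support $\mathbb R$, and it holds in Theorem 1. Under (F) it also holds whenever all initial values equal a sufficiently large constant. See Section 6.

**Theorem 2.** *Assume (F) or (S), and (A). Then $p_n=n^{-\beta}\ell(n)$ with $\ell$ slowly varying.*

Whether $\ell$ tends to a constant is governed by the covering radius
$$\eta(n)=\max_{g\in G}\ \min_{0\le j\le n}|g-\gamma^j|,$$
which decreases to $0$.

**Theorem 3.** *Assume (F) and (A), with $p>2$ if $m=1$. Then $\lim n^\beta p_n$ exists in $(0,\infty]$. It is finite if and only if*
$$\sum_{n\ge1}\frac{\eta(n)^2}{n}<\infty. \tag{1.3}$$

**Corollary 4.** *Under the assumptions of Theorem 3, and in particular for Gaussian noise and any critical $Q$, the following hold.*

(a) *If $Q$ has algebraic coefficients, then $p_n\sim Cn^{-\beta}$ with $0<C<\infty$.*

(b) *Suppose $\Lambda=\{1,e^{\pm i\theta}\}$, where $\theta/2\pi$ is irrational with continued fraction denominators $q_k$. If $\sum_kq_k^{-2}\log q_{k+1}<\infty$, then $p_n\sim Cn^{-\beta}$. Otherwise $n^\beta p_n\to\infty$.*

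The moment threshold $2\beta$ cannot be lowered in general (Section 6). We do not compute $\theta_m$ for $m\ge3$, and Theorem 3 leaves out the case $m=1$, $p=2$.

**Method.** Denisov and Wachtel [DW1] test the walk against an explicit harmonic function of the limit process and estimate its derivatives. No such formula is available here. We obtain the function from a quasi-stationary spectral problem, a standard device (compare [AMZ]), and use its monotonicity in place of derivative bounds. A bootstrap across scales then deduces Theorem 2 from the ordinary invariance principle. For Theorem 3, the main step is a regularity estimate, Lemma 10, which makes Lindeberg's method work with only two moments. Encoding oscillating modes by a minimum over rotations is an idea from [DDY].

## 2. Scaling

Constants $c,C,\delta>0$ may change from line to line. We write $n/2$ for $\lfloor n/2\rfloor$, and $\mathcal F_n=\sigma(\xi_1,\dots,\xi_n)$. The space $\mathcal E$ carries the supremum norm.

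A *path* is a càdlàg function $x:[1,\infty)\to\mathcal E$, written $x(t,g)$, with finite norm
$$\|x\|=\sup_{t,g}|x(t,g)|/t^{m-1}.$$
Paths are ordered pointwise. With $e(t,g)=t^{m-1}$, we have $-\|x\|e\le x\le\|x\|e$.

Let $\mathcal P$ be the space of paths that are polynomials in $t$ of degree less than $m$, and let $d=\dim\mathcal P$. If $x$ is polynomial on $[s,\infty)$, put
$$D_sx(t,g)=s^{1-m-1/\alpha}x(st,g).$$
Then $D_sx\in\mathcal P$ and $\|D_sx\|\le s^{-1/\alpha}\|x\|$.

A càdlàg function $w:[a,b]\to\mathcal E$ *drives* the path $\int_{(a,b\wedge t]}(t-u)^{m-1}dw_u$. By integration by parts, this path has norm at most $\sup_u|w_u-w_a|$. Let $\Gamma_{a,b}$ be the path driven by $B$ on $[a,b]$.

For a given $n$, define
$$k_i(t,g)=(t-i/n)^{m-1}\mathbf 1_{t\ge i/n}\,H(g\gamma^{-i}),$$
$$Y_n=b_n^{-1}\sum_{i\le n}\xi_ik_i\in\mathcal P,\qquad Z_{n,N}=b_n^{-1}\sum_{n<i\le N}\xi_ik_i .$$
Then
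$$Y_N=\frac{b_n}{b_N}\Big(\frac Nn\Big)^{1/\alpha}D_{N/n}(Y_n+Z_{n,N}). \tag{2.1}$$
Summing geometric series shows that, for every interval $J$ of integers,
$$\sum_{i\in J}H(g\gamma^{-i})H(g'\gamma^{-i})=|J|\sum_\lambda|c_\lambda|^2g_\lambda\overline{g'_\lambda}+O(1). \tag{2.2}$$
Hence, if $N/n\to s$, the driver of $Z_{n,N}$ converges in law to $B$ on $[1,s]$. This follows from the functional Lindeberg theorem under (F), and from Skorokhod's theorem under (S).

Put
$$M_n=\max_\lambda\max_{l\le n}\Big|\sum_{i\le l}\lambda^{-i}\xi_i\Big|,\qquad W_n=1+M_n/b_n,$$
where $\lambda$ runs over all unimodular roots. Abel summation gives $\|Y_n\|\le CW_n$.

We have $\sup_n\mathbb EW_n^p<\infty$. Under (F) this follows from the inequalities of Doob and Rosenthal. Under (S) it follows from the boundedness of moments of order $p<\alpha$ of the normalized sums [AG] and the maximal inequality for i.i.d. sums [MS]. Since $M_N$ is at most $M_n$ plus an independent copy of $M_{N-n}$,
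$$\mathbb E[W_N^p\mid\mathcal F_n]\le C(b_n/b_N)^pW_n^p+C\qquad(N\ge n). \tag{2.3}$$

Finally, fix $s$ and let $n\le N\le sn$. For all $j>n$,
$$\Big|\frac{\hat X_{N,j}}{n^{m-1}b_n}-(Y_n+Z_{n,N})(j/n,\gamma^j)\Big|\le R_n\,(j/n)^{m-1}, \tag{2.4}$$
where
$$R_n=C\Big(\frac1{b_n}+\frac{W_N}{n}+\mathbf 1_{m=1}\max_{n/2<i\le N}\frac{|\xi_i|}{b_n}\Big).$$
Indeed, the initial values contribute $O(j^{m-1})$ to $\hat X_{N,j}$. If $m\ge2$, the remainder $\tilde h$ contributes $O(j^{m-2}M_N)$ by Abel summation. If $m=1$, then $\tilde h$ decays exponentially, and we split its contribution at $i=n/2$. Note that $\hat X_{N,j}=X_j$ for $j\le N$.

## 3. The limiting semigroup

For $s>1$ and $y\in\mathcal P$, define
$$T_sf(y)=\mathbb E\big[f(D_s(y+\Gamma_{1,s}));\ y+\Gamma_{1,s}>0\text{ on }[1,s]\times G\big].$$
Self-similarity gives $T_sT_{s'}=T_{ss'}$. The function $T_s1$ is nondecreasing in $y$. Every $T_sf$ vanishes outside the open convex set
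$$O=\{y\in\mathcal P:y(1,g)>0\text{ for all }g\}.$$

**Proposition 5.** *The limit (1.2) exists in $(0,\infty)$. If $Q=(z-1)^m$, then $\beta\le1-\rho$, where $\rho=1/2$ in the Brownian case.*

*There are a nondecreasing function $\varphi$ and a probability measure $\nu$ on $O$ with the following properties.*

- *$\varphi$ is continuous and positive on $O$, and zero elsewhere.*
- *$\nu$ charges every nonempty open subset of $O$.*
- *$\nu(\varphi)=1$ and $T_s\varphi=s^{-\beta}\varphi$.*

*Let $p>\alpha\beta$, with $p<\alpha$ if $\alpha<2$, and put $V(y)=(1+\|y\|)^p$. Then $\varphi\le CV$ and*
$$\sup_{|f|\le V}\ \sup_y\frac{|s^\beta T_sf(y)-\varphi(y)\nu(f)|}{V(y)}\longrightarrow0\qquad(s\to\infty). \tag{3.1}$$

*Proof.* **Irreducibility.** On a bounded interval, $B$ stays uniformly close to any given continuous function starting at $0$ with positive probability. For stable processes with $0<\rho<1$, this follows from the small deviation criterion of [S], applied to $B$ minus a linear drift on successive intervals.

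Let $y,y'\in O$. A partition of unity gives a smooth path $x$ that equals $y$ near $t=1$, is positive on $[1,s]\times G$, and satisfies $D_sx=y'$. By Taylor's formula, $x-y$ has a smooth driver. Therefore
$$T_s\mathbf 1_U(y)>0\quad\text{for }y\in O\text{ and nonempty open }U\subset O. \tag{3.2}$$
The same support property gives $T_s1<1$.

For now, define $\beta=\liminf_s(-\log T_s1(e))/\log s$. Let $U_0=\{y:\|y-2e\|<1/2\}$. By monotonicity, $T_{2^k}1(e)\ge(T_2\mathbf 1_{U_0}(e))^k$, so $\beta<\infty$. If $Q=(z-1)^m$, then by [B],
$$T_s1(e)\ge\mathbb P\big(\inf\nolimits_{[1,s]}B>-1\big)\ge cs^{-(1-\rho)}.$$
So a value of $p$ as in the statement exists. We work on the Banach space of Borel functions with norm $\sup|f|/V$.

**Continuity and compactness.** Let $P_s$ be the operator $T_s$ without killing. The vector $D_s\Gamma_{1,s}$ has a bounded density, because its characteristic function is at most $e^{-c|\theta|^\alpha}$ in modulus. Thus the density of $P_s(y,\cdot)$ depends continuously on $y$ in $L^1(V\,dy)$.

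As $r\downarrow1$, the continuous functions $P_rT_{s/r}f$ converge to $T_sf$ locally uniformly on $O$, since the probability of killing before time $r$ tends to zero. So $T_sf$ is continuous on $O$.

Suppose $|f_k|\le V$. Along a subsequence, $f_k/V$ converges weak-$*$ in $L^\infty(dy)$. Then $T_{\sqrt s}f_k$ converges pointwise. By domination by $P_{\sqrt s}$ and the $L^1$-continuity above, $T_sf_k$ converges locally uniformly. Thus $\mathbf 1_{\{\|y\|\le A\}}T_s$ is compact for every $A$. Moreover,
$$\limsup_{\|y\|\to\infty}P_sV(y)/V(y)\le s^{-p/\alpha}. \tag{3.3}$$
The essential spectral radius of $T=T_2$ is therefore at most $2^{-p/\alpha}$. Its spectral radius $r$ is at least $2^{-\beta}>2^{-p/\alpha}$.

**The leading eigenvalue.** Since $T$ is positive, $r$ is a pole of its resolvent. The leading Laurent coefficient $\Pi$ is a nonzero positive operator with $T\Pi=\Pi T=r\Pi$. Set $\varphi=\Pi V$ and $\nu(f)=\Pi f(e)$. By (3.2), $\varphi$ is positive on $O$, so $\nu\ne0$.

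If $V\ge f_k\downarrow0$, then Dini's theorem and (3.3) give $\lim_k\nu(f_k)\le Cr^{-j}2^{-jp/\alpha}$ for every $j$. Hence $\nu$ is a measure. It is carried by $O$, and it has full support there by (3.2).

Let $T\psi=\zeta\psi$ with $|\zeta|=r$ and $\psi\ne0$. Then $T|\psi|\ge r|\psi|$, and integration against $\nu$ gives equality $\nu$-almost everywhere. By (3.2) and continuity, $\psi$ has constant argument on $O$. So $\zeta=r$, and $\psi$ vanishes nowhere on $O$. The eigenspace is therefore one-dimensional. There is no Jordan block, because $(T-r)\psi=\varphi$ would give $\nu(\varphi)=0$.

After normalization, it follows that $r^{-k}T^k\to\varphi\otimes\nu$ in operator norm. Each $T_s$ commutes with this projection, so $T_s\varphi=c(s)\varphi$ and $\nu T_s=c(s)\nu$. The function $c(s)=\nu(T_s1)<1$ is multiplicative and monotone, hence a negative power of $s$. This gives (3.1) with that power. Taking $f=1$ and $y=e$ identifies the power as $\beta$. Finally, (3.1) shows that $\varphi$ is nondecreasing and that $\varphi$ and $\nu$ do not depend on $p$. ∎

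## 4. Proof of Theorem 2

Fix $q\in(\alpha\beta,p)$, with $q>1$ under (F). Then $\varphi(y)\le C(1+\|y\|)^q$. Put
$$\mu_n(f)=\mathbb E[f(Y_n);\tau>n],\qquad \pi_n=\mu_n(\varphi),\qquad v_n=\mathbb E[W_n^p;\tau>n].$$
The sequence $b_n$ is regularly varying with index $1/\alpha$. So (2.3) gives, for some $\beta'>\beta$ and all $N\ge n$,
$$v_N\le\mathbb E[W_N^p;\tau>n]\le C(n/N)^{\beta'}v_n+Cp_n\le Cv_n. \tag{4.1}$$

**Lemma 6.** (a) *Let $f$ be Borel, continuous on $O$, and satisfy $0\le f(y)\le C(1+\|y\|)^q$. If $N/n\to s>1$, then*
$$\mu_N(f)=\mu_n(T_sf)+o(v_{n/2}).$$

(b) $p_n\ge n^{-\beta-o(1)}$.

*Proof.* (a) Let $\delta_n\to0$ slowly enough. By (4.1), Markov's inequality and independence,
$$\mathbb P(R_n\ge\delta_n,\ \tau>n/2)=o(v_{n/2}).$$
For $m=1$ we use here that $\max_{i\le N}|\xi_i|/\sqrt n\to0$ in probability. By Hölder's inequality, this event contributes $o(v_{n/2})$ to the expectation of $f(Y_N)$.

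Let $y_N$ be the right side of (2.1) with $Y_n$ replaced by $y$. Put
$$F_n^\pm(y)=\mathbb E\big[f(y_N);\ (y\pm\delta_ne+Z_{n,N})(j/n,\gamma^j)\ge0\text{ for }n<j\le N\big].$$
By (2.4), $\mu_N(f)$ lies between $\mu_n(F_n^-)$ and $\mu_n(F_n^+)$, up to $o(v_{n/2})$. It remains to bound $\mu_n(|F_n^\pm-T_sf|)$. The region $\|y\|>A$ contributes at most $CA^{q-p}v_{n/2}$.

Call $y$ *regular* if $y\notin\partial O$ and the minimum of $y+\Gamma_{1,s}$ on $[1,s]\times G$ is almost surely nonzero. This minimum increases strictly along each line $y+\mathbb Re$, so each such line contains only countably many irregular points. Hence Lebesgue-almost every $y$ is regular.

The points $(j/n,\gamma^j)$ become dense in $[1,s]\times G$. If $y$ is regular and $y'\to y$, the invariance principle and uniform integrability therefore give $F_n^\pm(y')-T_sf(y')\to0$.

It follows that, for $\varepsilon>0$, the compact set
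$$\Big\{\|y\|\le A:\limsup_{n\to\infty,\ y'\to y}|F_n^\pm(y')-T_sf(y')|\ge\varepsilon\Big\}$$
is null. Choose a compact neighbourhood $U$ of it with arbitrarily small Lebesgue measure. For large $n$, we have $|F_n^\pm-T_sf|<\varepsilon$ on the rest of the ball.

Now $Y_n$ is an $\mathcal F_{n/2}$-measurable vector plus an independent vector that converges in law to a vector with bounded density. Therefore $\limsup\mu_n(U)/p_{n/2}\le C\,\mathrm{Leb}(U)$. Let $\mathrm{Leb}(U)\to0$, then $\varepsilon\to0$, then $A\to\infty$.

(b) Let $\mathcal A_n$ be the event in (A). Fix an integer $s\ge2$ and put $N=sn$. Apply (2.4) to the innovations after time $n$ alone. On $\mathcal A_n$, this gives
$$\hat X_{N,j}\ge n^{m-1}b_n\big((1-R')e+Z_{n,N}\big)(j/n,\gamma^j)\qquad(j>n),$$
where $R'$ is independent of $\mathcal F_n$ and tends to $0$ in probability. By the portmanteau theorem, for all large $n$,
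$$\mathbb P(\mathcal A_{sn}\mid\mathcal A_n)\ge\tfrac12T_s\mathbf 1_{U_0}(e).$$
By (3.1), the right side is at least $cs^{-\beta}$ for large $s$, with $c$ independent of $s$. Iterate from a large $n$ supplied by (A), and then let $s\to\infty$. ∎

The errors in Lemma 6(a) are measured by $v_{n/2}$. We now show that this is at most a constant times $\pi_n$.

Fix a large integer $K$ and put
$$\bar\pi_k=K^{k\beta}\pi_{K^k},\qquad\bar p_k=K^{k\beta}p_{K^k},\qquad\bar v_k=K^{k\beta}v_{K^{k-1}}.$$
By (4.1), we may choose $K$ so that
$$\bar v_{k+1}\le\tfrac12\bar v_k+C\bar p_{k-1}. \tag{4.2}$$
Lemma 6(a) and (3.1) give, for fixed $i\ge1$ and $k\to\infty$,
$$\bar\pi_{k+i}=\bar\pi_k+o(\bar v_k),\qquad \bar p_{k+i}\le\bar\pi_k+(\kappa_i+o(1))\bar v_k,$$
where $\kappa_i\to0$ as $i\to\infty$. Also $\bar p_{k-1},\bar p_k\le C\bar v_k$. Iterating (4.2), we find constants $C_0$ and $l$ such that, for all large $k$,
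$$\bar v_{k+l}\le C_0\bar\pi_k+\tfrac13\bar v_k,\qquad\bar\pi_{k+l}=\bar\pi_k+o(\bar v_k). \tag{4.3}$$

Consider $k\in l\mathbb N$. If $\bar v_k>6C_0\bar\pi_k$ for all large such $k$, then $\bar v_{k+l}\le\bar v_k/2$, contradicting Lemma 6(b). So $\bar v_k\le6C_0\bar\pi_k$ for arbitrarily large $k$. Once this holds for a large $k$, (4.3) gives
$$\bar v_{k+l}\le3C_0\bar\pi_k\le6C_0\bar\pi_{k+l}.$$
It therefore holds for all large $k\in l\mathbb N$.

Given a large $N$, choose $n=K^k$ with $k\in l\mathbb N$ and $N/n\in[K,K^{l+1}]$. Lemma 6(a), applied along subsequences on which $N/n$ converges, shows that $\pi_N\ge c\pi_n$. With (4.1) we obtain
$$v_{N/2}\le C\pi_N\quad\text{for all large }N. \tag{4.4}$$

Now Lemma 6(a) gives $\pi_N/\pi_n\to s^{-\beta}$ whenever $N/n\to s>1$. Let $f\ge0$ be bounded and continuous. Apply Lemma 6(a) with $n=\lfloor N/s\rfloor$, use (3.1) and (4.4), and let $N\to\infty$ and then $s\to\infty$. This gives $\mu_N(f)/\pi_N\to\nu(f)$. In particular $p_N\sim\pi_N$, and Theorem 2 follows. ∎

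Write $\mathbb P_n$ and $\mathbb E_n$ for conditioning on $\tau>n$. We have also proved
$$Y_n\Rightarrow\nu\ \text{ under }\mathbb P_n,\qquad \mathbb E_nW_n^p\le C,\qquad p_{n/2}\le Cp_n. \tag{4.5}$$

## 5. Proof of Theorem 3

In this section $n$ is a large power of $2$. The symbol $\varepsilon_n$ denotes any nonnegative sequence with $\sum_k\varepsilon_{2^k}<\infty$. Put $\sigma_n^2=\mathbb E[\xi^2;|\xi|\le\sqrt n]$. The following sequences are of type $\varepsilon_n$:
$$\sigma_n-\sigma_{n/2},\qquad l_n:=n^{1-q/2}\,\mathbb E[|\xi|^q;|\xi|>\sqrt n],\qquad n^{-1/4}\,\mathbb E[|\xi|^{5/2};|\xi|\le\sqrt n]. \tag{5.1}$$
The first telescopes. The other two are summable by Fubini's theorem and $\mathbb E\xi^2<\infty$, except that for $l_n$ with $q\ge2$ we use $p>q$.

We will compare times $2n$ and $4n$ with an error of type $\varepsilon_n$.

### 5.1 Four approximation lemmas

Let $s\in\{2,4\}$ and consider paths that are polynomial on $[s,\infty)$. A measurable functional $\Psi$ of such paths is *admissible* if it is nondecreasing and $0\le\Psi(x)\le C(1+\|x\|)^q$. All estimates below are uniform over admissible functionals with a given constant.

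Let $Z,Z'$ be random paths independent of $\mathcal F_n$. We write $Z\approx Z'$ if their norms have bounded $p$-th moments and, for some $\delta>0$ and some coupling,
$$\mathbb P(\|Z-Z'\|>n^{-\delta})\le Cn^{-\delta}.$$

**Lemma 7.** *If $Z\approx Z'$ and $\Psi$ is admissible, then for some $\delta'>0$,*
$$\mathbb E_n\Psi(Y_n+Z)=\mathbb E_n\Psi(Y_n+Z')+O(n^{-\delta'}).$$

*Proof.* Put $F(y)=\mathbb E\Psi(y+Z)$ and $r=n^{-\delta}$, where we may assume $\delta\le1/2$. By monotonicity and Hölder's inequality,
$$|\mathbb E\Psi(y+Z')-F(y)|\le F(y+re)-F(y-re)+Cr^{1-q/p}(1+\|y\|)^q.$$

Write $Y_n=D_2Y_{n/2}+n^{-1/2}\sum_{n/2<i\le n}\xi_ik_i$. The $k_i$ are bounded, and the covariance of the last term tends to a nondegenerate limit. Its characteristic function is therefore at most $e^{-c|\theta|^2}$ in modulus for $|\theta|\le c\sqrt n$.

Esseen's inequality [E] bounds the mass of a ball of radius $r$ by $Cr^d$ times the integral of this modulus over $|\theta|\le c/r$. With (4.5), we get $\mathbb P_n(\|Y_n-y\|\le r)\le Cr^d$ for all $y$.

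By monotonicity, $F(y+re)-F(y-re)$ is at most the average of $F(y'+2re)-F(y'-2re)$ over $\|y'-y\|\le r$. Thus, for $A\ge1$,
$$\begin{aligned}\mathbb E_n[F(Y_n+re)-F(Y_n-re)]&\le C\int_{\|y\|\le A+1}\big(F(y+2re)-F(y-2re)\big)\,dy+CA^{q-p}\\&\le CrA^{d-1+q}+CA^{q-p}.\end{aligned}$$
In the last step the two integrals cancel outside a shell of width $O(r)$. Take $A$ to be a small power of $n$. ∎

For $a<b$ in $\{1,2,4\}$, write $Z^{a,b}[\zeta]=n^{-1/2}\sum_{an<i\le bn}\zeta_ik_i$.

**Lemma 8.** *Let $\zeta_i$ be i.i.d. and centred, with variance $\sigma^2$, $\mathbb E|\zeta_i|^p\le C$ and $\mathbb E\zeta_i^4\le Cn^{3/4}$. Then $Z^{a,b}[\zeta]\approx\sigma\Gamma_{a,b}$.*

*Proof.* It suffices to couple the drivers uniformly. Split the indices into $J=\lfloor n^{1/100}\rfloor$ nearly equal blocks.

The third moments of the normalized summands total $O(n^{-1/8})$. By (2.2), the covariance of each block sum differs by $O(1/n)$ from that of the corresponding increment of $\sigma B$. Lindeberg's replacement, applied to indicators mollified at scale $n^{-1/32}$, shows that their Prokhorov distance is $O(n^{-1/32})$.

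By Strassen's theorem, we can couple the blocks independently so that the drivers differ by $O(Jn^{-1/32})$ at all block endpoints, except with probability $O(Jn^{-1/32})$.

The oscillation of either driver within a block has fourth moment $O(J^{-2})$. So all these oscillations are at most $J^{-1/8}$, except with probability $O(J^{-1/2})$. ∎

Let $e_*(t,g)=C\int_1^{t\wedge2}(t-u)^{m-1}du\ge0$, with $C$ chosen so that $e_*\ge e$ for $t\ge3/2$. Let $[B]$ be the $1/3$-Hölder norm of $B$ on $[1,4]$.

**Lemma 9.** *Let $\Gamma=\sigma\Gamma_{1,2}+\sigma'\Gamma_{2,4}$, where $\sigma\in[\frac12,1]$ and $\sigma'\in[0,1]$, with $\sigma'=0$ if $s=2$. Let $x$ be deterministic and $\Psi$ admissible. Put $\mathcal N=1+\|x\|+[B]$ and $r=a+a'\mathcal N$, where $0\le a,a'\le C$. Then*
$$\mathbb E\big[\Psi(x+\Gamma+re_*)-\Psi(x+\Gamma-re_*)\big]\le C(1+\|x\|)^q\min\{1,\ a+a'(1+\|x\|)\}.$$

*Proof.* The bound with $1$ in place of the minimum is immediate.

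For the other bound, write $B=B'+\chi w_*$. Here $w_*$ is the driver of $e_*$, and $\chi$ is a nondegenerate real Gaussian variable independent of $B'$. Condition on $B'$ and put $\mathcal N'=1+\|x\|+[B']$. Then $f(\chi)=\Psi(x+\Gamma)$ is nondecreasing and at most $C(\mathcal N'+|\chi|)^q$.

When $\chi\in[j,j+1]$, adding $\pm re_*$ shifts $\chi$ by at most $r_j=C(a+a'(\mathcal N'+|j|))$. Moreover,
$$\int_j^{j+1}\big(f(u+r_j)-f(u-r_j)\big)\,du\le2r_jf(j+1+r_j)\le Cr_j(\mathcal N'+|j|)^q.$$
Sum over $j\in\mathbb Z$ with Gaussian weights, and average over $B'$. ∎

**Lemma 10.** *Let $m\ge2$, $s=4$, $2n<i\le4n$ and $\sigma\in[\frac12,1]$. For admissible $\Psi$ and deterministic $x$, put*
$$\psi(r)=\mathbb E\Psi(x+rk_i+\sigma\Gamma_{1,4}),\qquad A=(1+\|x\|)^q.$$
*There are $d_0,d_1,d_2=O(A)$ such that*
$$|\psi(r)-d_0-d_1r-d_2r^2|\le CA|r|^{5/2}\qquad(|r|\le2).$$

*Proof.* The driver of $k_i$ is a single jump at time $i/n$. Let $u=2^{-j}$ with $j\ge1$. Spread the jump linearly over $[i/n-u^{3/2},\,i/n]$, and call the resulting path $\tilde k$.

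Both paths vanish for $t\le3/2$. Since $m\ge2$, we have $|k_i-\tilde k|\le Cu^{3/2}e_*$. By Lemma 9, replacing $k_i$ by $\tilde k$ changes $\psi(r)$ by at most $CAu^{5/2}$ when $|r|\le u$.

The path $\tilde k$ has Cameron–Martin norm $\kappa\le Cu^{-3/4}$. So the modified function equals
$$\mathbb E\big[\Psi(x+\sigma\Gamma_{1,4})\,e^{r\kappa\chi-r^2\kappa^2/2}\big]$$
for a standard normal variable $\chi$. By Cauchy–Schwarz, on $|r|\le u$ it differs from its Taylor polynomial $P_j$ of degree $9$ by at most $CA(u\kappa)^{10}\le CAu^{5/2}$. Hence
$$|\psi-P_j|\le CAu^{5/2}\quad\text{on }[-u,u].$$

It follows that the coefficients of $P_1$ are $O(A)$, and that the coefficient of $r^l$ in $P_j-P_{j+1}$ is $O(Au^{5/2-l})$. For $l\le2$, the coefficient of $r^l$ in $P_j$ therefore converges to some $d_l$, with error $O(Au^{5/2-l})$. For $l\ge3$, that coefficient is itself $O(Au^{5/2-l})$.

For $|r|\le1/2$, choose $u$ with $u/2<|r|\le u$ to conclude. For larger $|r|$ the claim is trivial. ∎

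### 5.2 A one-step recursion

For $s\in\{2,4\}$ and $\sigma\in[\frac12,1]$, define the admissible functional
$$\Phi_s^\sigma(x)=\varphi(D_sx/\sigma)\,\mathbf 1\{x(j/n,\gamma^j)\ge0\text{ for }n<j\le sn\}.$$
Put $\pi_N(\sigma)=\mathbb E[\varphi(Y_N/\sigma);\tau>N]$.

By (4.5), $\mathbb P_n(R_n>n^{-\delta})\le Cn^{-\delta}$ for some $\delta>0$. When $m=1$, this uses $p>2$. Sandwiching by (2.4), and using Hölder's inequality and Lemma 7, we get
$$\pi_{sn}(\sigma)/p_n=\mathbb E_n\Phi_s^\sigma(Y_n+Z^{1,s}[\xi])+O(\varepsilon_n). \tag{5.2}$$

**Step 1: small innovations.** For $i>n$, let $I_i=\mathbf 1\{|\xi_i|>n^{3/8}\}$ and $\omega_i=\xi_iI_i-\mathbb E\xi_iI_i$. If $I_i=0$, put $\xi_i^\circ=\xi_i$. Otherwise, draw $\xi_i^\circ$ independently from the law of $\xi$ given $|\xi|\le n^{3/8}$. Then $\xi_i^\circ$ is independent of $(I_i,\omega_i)$, and
$$\xi_i=(\xi_i^\circ-\mathbb E\xi_i^\circ)+\omega_i-(I_i\xi_i^\circ-\mathbb EI_i\xi_i^\circ).$$
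Since $\mathbb EI_i\le n^{-3/4}$, the last term produces a path of expected norm $O(n^{-1/4})$.

Put
$$\varsigma_1^2=\mathbb E[\omega_i^2;|\xi_i|\le\sqrt n],\qquad\varsigma^2=\sigma_n^2-\varsigma_1^2.$$
As $|\mathbb E\xi_iI_i|\le n^{-3/8}$, we have $\operatorname{Var}\xi_i^\circ=\varsigma^2+O(n^{-3/4})$, and $\varsigma\to1$. Lemma 8 gives
$$Z^{1,s}[\xi]\approx\varsigma\Gamma_{1,s}+Z^{1,s}[\omega],$$
with independent summands on the right. Write
$$x_0=Y_n+Z^{1,2}[\omega],\qquad U=x_0+\varsigma\Gamma_{1,2}.$$
By Lemma 7,
$$\pi_{2n}(\sigma)/p_n=\mathbb E_n\Phi_2^\sigma(U)+O(\varepsilon_n). \tag{5.3}$$

**Step 2: large innovations.** Take $s=4$. We replace the $\omega_i$ with $2n<i\le4n$ by independent $N(0,\varsigma_1^2)$ variables.

If $m=1$, then $p>2$ and $\mathbb E\omega_i^2=O(n^{-\delta})$. Both the old and the new path are then $\approx0$ by Doob's inequality, and Lemma 7 applies.

If $m\ge2$, we replace the variables one at a time. Apply Lemma 10 conditionally on $Y_n$ and on all the other discrete variables. The corresponding factor $A$ has bounded $\mathbb E_n$-expectation. On $\{|\xi_i|\le\sqrt n\}$ use the expansion in that lemma. On the complement use
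$$|\psi(r)-d_0-d_1r|\le CA|r|^q\qquad(|r|\ge1/2).$$
By (5.1),
$$\mathbb E\psi(\omega_i/\sqrt n)=d_0+d_2\varsigma_1^2/n+O(A\varepsilon_n/n).$$
The same formula holds for the Gaussian replacement. The total error is therefore $O(\varepsilon_n)$.

In both cases, Lemmas 7 and 8 convert the new Gaussian variables into Brownian noise on $[2,4]$. Since $\varsigma^2+\varsigma_1^2=\sigma_n^2$,
$$\pi_{4n}(\sigma_n)/p_n=\mathbb E_n\Phi_4^{\sigma_n}(U+\sigma_n\Gamma_{2,4})+O(\varepsilon_n). \tag{5.4}$$

**Step 3: a tail estimate.** We claim that, uniformly in $a>0$,
$$\mathbb E_n\big[(1+\|x_0\|)^q\min\{1,a(1+\|x_0\|)\}\big]\le Ca+\varepsilon_n. \tag{5.5}$$

Split $\xi_i=\xi_i'+\xi_i''$, where $\xi_i''$ is the centred version of $\xi_i\mathbf 1\{|\xi_i|>\sqrt i\}$. Define $M_n'$ and $M_n''$ from these sequences as we defined $M_n$. Put
$$u_n'=\mathbb E_n(M_n'/\sqrt n)^{q+1},\qquad u_n''=\mathbb E_n(M_n''/\sqrt n)^q.$$

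Fix a large power $K$ of $2$. By the inequalities of Doob and Rosenthal, the indices in $(n,Kn]$ have corresponding unconditional moments $O(1)$ and $O(l_n)$. We know that $p_n/p_{Kn}\to K^\beta$ and $q>2\beta$. So, arguing as for (2.3), for large $n$,
$$u'_{Kn}\le\tfrac12u_n'+C,\qquad u''_{Kn}\le\tfrac12u_n''+Cl_n.$$
Thus $u_n'\le C$ and $u_n''\le\varepsilon_n$.

Split the $\omega_i$ in the same way at level $\sqrt n$. We obtain $1+\|x_0\|\le A'+A''$, with $\mathbb E_n(A')^{q+1}\le C$ and $\mathbb E_n(A'')^q\le\varepsilon_n$. The integrand in (5.5) is at most $Ca(A')^{q+1}$ if $A''\le A'$, and at most $C(A'')^q$ otherwise. This proves the claim.

Changing $\sigma_n$ to $\sigma_{n/2}$ in (5.3) perturbs the argument of $\varphi$ by at most $C(\sigma_n-\sigma_{n/2})\|U\|$ in norm. Apply Lemma 9 to $\Psi(x)=\varphi(D_2x/\sigma_n)$, and then (5.5). This gives
$$\pi_{2n}(\sigma_n)=\pi_{2n}(\sigma_{n/2})+O(\varepsilon_np_n). \tag{5.6}$$

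**Step 4: the eigenfunction equation.** Put
$$\tilde\Phi(x)=\Phi_4^{\sigma_n}(x)\,\mathbf 1\{x>0\text{ on }[2,4]\times G\},$$
$$\Delta_n=\mathbb E_n\big[(\Phi_4^{\sigma_n}-\tilde\Phi)(U+\sigma_n\Gamma_{2,4})\big]\ge0.$$
Since $T_2\varphi=2^{-\beta}\varphi$,
$$\mathbb E\big[\tilde\Phi(U+\sigma_n\Gamma_{2,4})\mid U\big]=2^{-\beta}\Phi_2^{\sigma_n}(U).$$
Together with (5.3), (5.4) and (5.6), this yields
$$\pi_{4n}(\sigma_n)=2^{-\beta}\pi_{2n}(\sigma_{n/2})+p_n\big(\Delta_n+O(\varepsilon_n)\big). \tag{5.7}$$

### 5.3 The arithmetic term

The quantity $\Delta_n$ accounts for paths that become nonpositive only at points of $[2,4]\times G$ missed by the orbit.

**Lemma 11.** *For large $n$,* $\ c\,\eta(4n)^2\le\Delta_n\le C\eta(\sqrt n)^2+\varepsilon_n$.

*Proof of the upper bound.* Let $x=U+\sigma_n\Gamma_{2,4}$ and $\mathcal N=1+\|x_0\|+[B]$. On $[2,4]\times G$, the function $x$ is $1/3$-Hölder in $t$ and $C^2$ in $g$, with constants at most $C\mathcal N$.

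Let $(t,g)$ minimize $x$ on this set. There is $j\in(2n,4n]$ with $|j/n-t|\le Cn^{-1/2}$ and $|\gamma^j-g|\le\eta(\sqrt n)$. The group $G$ is a compact submanifold, and the derivative of $x(t,\cdot)$ along $G$ vanishes at $g$. Hence
$$x(j/n,\gamma^j)\le x(t,g)+r,\qquad r=C\mathcal N\big(\eta(\sqrt n)^2+n^{-1/6}\big).$$
It follows that $\Phi_4^{\sigma_n}(x)\le\tilde\Phi(x+2re_*)$. Now apply Lemma 9 to $\tilde\Phi$, and then (5.5).

*Proof of the lower bound.* We may assume $\eta:=\eta(4n)>0$.

**Reduction to an invariant problem.** Put $z=U/\sigma_n$. By (4.5) and the full support of $\nu$, and because $Z^{1,2}[\omega]\to0$ in probability, we have $\mathbb P_n(\|z-e\|\le1/4)\ge c$. Condition on such a $z$.

Fix a smooth path $x_*$ that is independent of $g$, equals $e$ for $t\notin(5/2,7/2)$, and has minimum $0$. Fix a smooth function $\vartheta(t)\in[0,1]$ that equals $0$ for $t\le9/4$ and $1$ for $t\ge5/2$. Put
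$$x_z=x_*+(1-\vartheta)(z-e).$$
The path $x_z-z$ has a driver on $[2,4]$ that is bounded in $C^2$, uniformly in $z$. Use the Cameron–Martin formula to replace $z+\Gamma_{2,4}$ by $x_z+\Gamma_{2,4}$. By integration by parts, the density is bounded below on the event
$$\mathcal B=\Big\{\sup_{[2,4]}|B-B_2|\le1/4\Big\}.$$

On $\mathcal B$ we have $x_z+\Gamma_{2,4}\ge e/2$ for $t\le5/2$ and for $t\ge4$. In particular, the factor $\varphi$ is bounded below. Define
$$F(g)=\min_{5/2\le t\le4}(x_*+\Gamma_{2,4})(t,g),\qquad\mathcal O=\{\gamma^j:2n\le j\le4n\}.$$
It suffices to prove
$$\mathbb P\big(\mathcal B,\ \min\nolimits_GF\le0,\ F>0\text{ on }\mathcal O\big)\ge c\eta^2. \tag{5.8}$$

**A shallow, nondegenerate minimum.** Fix a small $\kappa>0$. Let $\mathcal B_r$ be the event that $\mathcal B$ holds and some $g_*\in G$ satisfies
$$-r\le F(g_*)\le0,\qquad F(g)\ge F(g_*)+\kappa|g-g_*|^2\quad\text{for all }g. \tag{5.9}$$
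We claim that $\mathbb P(\mathcal B_r)\ge cr$ for $r\le\kappa$.

Write $\Gamma_{2,4}=\Gamma'+\vartheta v$, where $v$ is a nondegenerate Gaussian vector in $\mathcal E$ independent of $\Gamma'$. With positive probability, the driver of $\Gamma'$ is bounded by $\kappa$. Condition on such a $\Gamma'$. Then $F=F_0+v$, where $F_0$ is continuous and $|\min F_0|\le C\kappa$.

Let $\mathcal V$ be the closed set of $v$ for which the growth condition in (5.9) holds at some $g_*$. We estimate its volume by a standard monotonicity argument from convex analysis. In the $L^2(G)$ inner product, evaluation at $g$ is represented on $\mathcal E$ by
$$K_g(g')=\sum_\lambda g'_\lambda\overline{g_\lambda}=|\Lambda|-\tfrac12|g-g'|^2.$$
For each $v$, choose a minimizer $g_v$ of $F_0+v$. Then $\Theta(v)=v-2\kappa K_{g_v}$ lies in $\mathcal V$.

Minimality gives $\langle v-v',K_{g_v}-K_{g_{v'}}\rangle\le0$. So $\Theta$ does not decrease $L^2$ distances, and hence does not decrease outer volume. Thus $\mathcal V\cap\{|v|\le C\kappa\}$ has volume at least $c(\kappa)>0$.

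The set $\mathcal V$ is invariant under adding constants, and adding a constant shifts $\min(F_0+v)$ by the same amount. By Fubini's theorem, the set of $v$ with $|v|\le C'\kappa$ that satisfy (5.9) has volume at least $cr$. For small $\kappa$, the event $\mathcal B$ holds for all these $v$. This proves the claim.

**Missing the orbit.** Let $S=\{g:\operatorname{dist}(g,\mathcal O)<\eta/2\}$. If $S$ had Haar measure greater than $1/2$, then $S\cdot S=G$. Every point would then be at distance less than $\eta$ from $\{\gamma^j:4n\le j\le8n\}$, contradicting the definition of $\eta(4n)$. So $S$ has measure at most $1/2$.

The law of $B$ and the event $\mathcal B_r$ are invariant under translations of $G$. Averaging over translations shows that, with probability at least $\mathbb P(\mathcal B_r)/2$, the event $\mathcal B_r$ holds with some $g_*\notin S$. Take $r=\kappa\eta^2/8$. Then $F\ge-r+\kappa\eta^2/4>0$ on $\mathcal O$, which proves (5.8). ∎

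### 5.4 Conclusion

For $n=2^k$, put $A_k=(4n)^\beta\pi_{4n}(\sigma_n)$. Since $\sigma_n\to1$, (4.5) gives $\pi_{4n}(\sigma_n)\sim p_{4n}$. So $A_k\sim n^\beta p_n$ by Theorem 2. Now (5.7) reads
$$A_k/A_{k-1}=1+(4^\beta+o(1))\Delta_n+O(\varepsilon_n),$$
where $0\le\Delta_n\to0$.

Hence $A_k$ has a finite positive limit if $\sum_k\Delta_{2^k}<\infty$, and tends to infinity otherwise. By Lemma 11 and the monotonicity of $\eta$, this sum is finite exactly when (1.3) holds. The uniform convergence theorem for regularly varying sequences extends the limit from powers of $2$ to all $n$. ∎

## 6. Applications

**Condition (A).** Suppose $\xi$ has support $\mathbb R$. With positive probability, $X_1,\dots,X_n$ are positive and the last $L$ of them are as close as we like to $2b_nj^{m-1}$. This sequence solves the homogeneous recursion, and every homogeneous solution is $O(j^{m-1})$. So (A) holds.

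For the other cases, (1.1) and Abel summation give
$$\sum_{i\le n}h_{j-i}\ge cnj^{m-1}\qquad(j\ge n,\ n\text{ large}).$$
Let $b>0$ lie in the support of $\xi$, and take $\xi_1,\dots,\xi_n$ sufficiently close to $b$. Then $X_1,\dots,X_n>0$ and $\hat X_{n,j}\ge\frac12cbnj^{m-1}$ for $j>n$, in each of the following situations:

- $Q=(z-1)^m$ and the initial values are zero;
- all initial values equal a sufficiently large constant.

If $\alpha>1$, then $b_n=o(n)$ and (A) follows. In Theorem 1(b) with $\alpha\le1$, the limit has positive jumps, so $b$ can be taken arbitrarily large and (A) again follows.

**Proof of Theorem 1.** Apply (3.1) with $f=1$ at the constant polynomial $y=1$. This shows that $\beta$ is the usual persistence exponent of the $(m-1)$ times integrated process. In the Brownian case $\beta\le1/2$, so after normalizing the variance, (F) holds with $p=2$. The group $G$ is trivial, and Theorem 3 gives (a).

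Theorem 2 gives (b). By [PS, Theorem A], an integrated stable process stays below a positive level up to time $t$ with probability $\asymp t^{-\rho/(1+\alpha(1-\rho))}$. Changing signs replaces $\rho$ by $1-\rho$ and gives $\theta_2(\alpha,\rho)$. ∎

**Proof of Corollary 4.** (a) The roots are algebraic. Liouville's inequality gives $|\prod_\lambda\lambda^{l_\lambda}-1|\ge e^{-C|l|}$ for every $l\in\mathbb Z^\Lambda$ for which the product is not $1$.

Let $D=|\Lambda|$, and let $g'$ attain the maximum in the definition of $\eta(n)$. Put
$$f(g)=\prod_\lambda\Big|\frac1J\sum_{l=0}^{J-1}(g_\lambda\overline{g'_\lambda})^l\Big|^{4D}.$$
Then $\int_Gf\ge cJ^{-D}$, while $f(\gamma^j)\le C(J\eta(n))^{-4D}$ for $0\le j\le n$.

The frequencies of $f$ are $O(J)$, and its coefficients have absolute sum at most $1$. So its average over this orbit segment differs from $\int_Gf$ by at most $2e^{CJ}/n$. Taking $J=\lfloor c\log n\rfloor$ gives $\eta(n)\le C(\log n)^{-3/4}$, which implies (1.3).

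(b) For $n\ge q_k$, we have $\eta(n)\le C/q_k$. For $n\le q_{k+1}/4$, the points $j\theta/2\pi$ with $j\le n$ lie within $1/(4q_k)$ of multiples of $1/q_k$, so $\eta(n)\ge c/q_k$. Since $\sum_kq_k^{-2}\log(4q_k)<\infty$, condition (1.3) is equivalent to $\sum_kq_k^{-2}\log q_{k+1}<\infty$. ∎

**Sharpness of the moment threshold.** As for random walks in cones [DW2], one large jump can destroy universality. Take $Q=(z^k-1)(z-a)$ with $k\ge3$, small $a>0$, and zero initial values.

Here $m=1$, and $\beta$ is the exit exponent of a Brownian motion from the positive orthant of $\mathbb R^k$. Its covariance tends to a multiple of the identity as $a\to0$. By continuity of the principal Dirichlet eigenvalue of convex spherical domains, $\beta\to k/2>1$.

On the other hand, $h_j\ge a^{k-1}$ for all $j$. Hence every centred law of unit variance satisfies $p_n\ge\frac12\mathbb P(\xi\ge C\sqrt n)$. If $\mathbb E\xi_+^{p'}=\infty$ for some $p'\in(2,2\beta)$, then
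$$\limsup_n\frac{\log p_n}{\log n}\ge-\frac{p'}2>-\beta.$$
So the threshold $2\beta$ in (F) cannot be lowered in general.
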